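\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Var}{Var}

\title[Exact exponents for directed polymers]{Exact exponents for Brownian directed polymers in heavy tailed media, and depinning from a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Brownian directed polymers in a Poisson environment at an arbitrary fixed temperature. Suppose that the Poisson points carry weights with tail exponent $\alpha$, where $d+1<\alpha<2+3d/2$ and $d\geq1$ is the space dimension. We prove that the free energy fluctuates on the exact scale $t^{\chi}$ and the endpoint on the exact scale $t^{\xi}$, with
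$$\chi=\frac{d+2}{2\alpha-d},\qquad \xi=\frac{\alpha+1}{2\alpha-d}.$$
These are the values predicted by Zhang, by Krug, and by Biroli, Bouchaud and Potters. For $d\geq3$, we also prove that a weakly attractive line does not pin the polymer, however strong the disorder. The proofs rest on two inequalities which take the place of the local limit theorem outside weak disorder.

\bigskip
\noindent\textsc{R\'esum\'e:} Nous \'etudions, \`a temp\'erature fix\'ee quelconque, des polym\`eres browniens en milieu poissonien. Lorsque les poids ont une queue d'exposant $\alpha\in\,]d+1,2+3d/2[$, nous d\'eterminons l'ordre exact des fluctuations de l'\'energie libre et de l'extr\'emit\'e du polym\`ere. Pour $d\geq3$, nous montrons aussi qu'une droite faiblement attractive n'accroche pas le polym\`ere, quelle que soit l'intensit\'e du d\'esordre.
\end{abstract}

\maketitle

\section{Introduction}

A directed polymer is a random path whose law is reweighted by the rewards it collects from a random medium in space-time. The path must pay entropy to reach the favourable parts of the medium. The main problem of the theory is to find how far it travels and how much its free energy fluctuates.

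We work with two variants of the Brownian polymer in a Poisson medium of Comets and Yoshida \cite{CY}. In the first, the Poisson points carry independent weights with a power tail. In the second, the polymer is also attracted by the time axis. The original lattice model is due to Huse and Henley \cite{HH}, and \cite{Co} is a general account of the subject.

For $d\geq3$ and at high temperature, the polymer is diffusive and its endpoint obeys a local limit theorem. Sinai \cite{Si} proved this on the lattice in the $L^2$ region, and Vargas \cite{Va} gave a proof which also covers the Brownian model. Junk \cite{Ju} and Junk and Lacoin \cite{JL} extended the lattice result to the whole weak disorder phase. In strong disorder, one expects the free energy at time $t$ to fluctuate on a scale $t^\chi$ and the path to wander on a scale $t^\xi$. These exponents have been computed for solvable models in dimension one, such as \cite{Se}, and for ground states in Gaussian media with long range correlations \cite{DEP}. For media with a power tail, their values were predicted in every dimension around 1990 \cite{Zh,Kr}.

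Our purpose is to prove this prediction for the Brownian model when the predicted value of $\chi$ lies in $]1/2,1[$. The starting point is that two consequences of Gaussian local behaviour survive at every temperature, as inequalities for the averaged polymer. The first bounds the volume of the region that the polymer can reach at a given cost, and it leads to the exponents. The second bounds the probability of returning to the origin at given times. It shows that a defect line produces a depinning transition when $d\geq3$.

We do not obtain the whole conjectured picture. In dimension one, the prediction concerns $2<\alpha<5$ and we prove it for $2<\alpha<7/2$. The depinning transition is also expected for $d=2$, which we do not treat. Finally, we use the invariance of the medium under shears, so the proofs do not apply to the simple random walk.

Each section has two parts, one for the heavy tailed medium and one for the defect line. The models are defined below. In the second section we discuss earlier results and state our theorems, and in the third we prove them.

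\subsection{The Brownian model with heavy tailed weights}

\begin{itemize}
\item Under $P$, $(\omega_t)_{t\geq0}$ is a standard Brownian motion in $\R^d$ started at $0$. We write $p(t,x,y)$ for its transition density. We denote by $U(x)$ the closed ball of unit volume centered at $x$, and by $r$ its radius.

\item Let $\nu$ be a probability measure on $]0,\infty[$. Under $Q$, the environment $\eta$ is a Poisson random measure on $\R_+\times\R^d\times\,]0,\infty[$ with intensity $ds\,dx\,\nu(da)$. The path $\omega$ \emph{collects} the point $(s,x,a)$ if $\omega_s\in U(x)$, and $a$ is the \emph{weight} of this point. Let $H_{s,t}(\omega)$ be the total weight collected during $]s,t]$, and $H_t=H_{0,t}$.

\item For an inverse temperature $\beta>0$, the partition function and the polymer measure are
$$Z_t=P(e^{\beta H_t}),\qquad \mu_t(d\omega)=\frac{1}{Z_t}e^{\beta H_t(\omega)}P(d\omega).$$
Here and below a measure and its expectation are denoted by the same symbol.
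\end{itemize}
The choice $\nu=\delta_1$ gives the model of \cite{CY,Va}. We say that the weights have \emph{tail exponent} $\alpha$ if, for some positive constants $c_0,C_0$,
\begin{equation}\label{eq:tail}
c_0\,y^{-\alpha}\leq\nu([y,\infty[)\leq C_0\,y^{-\alpha},\qquad y\geq1.
\end{equation}

\subsection{The Brownian model with a defect line}

\begin{itemize}
\item The path and the environment are as above. We do not assume (\ref{eq:tail}), but only that $Z_t<\infty$ $Q$-a.s. for all $t$.

\item The time spent on the defect is $L_t=\int_0^t1_{\omega_s\in U(0)}\,ds$.

\item For a pinning strength $u\geq0$, we set
$$\widehat Z_{t,u}=P(e^{\beta H_t+uL_t}),\qquad
\widehat\mu_{t,u}(d\omega)=\frac{1}{\widehat Z_{t,u}}e^{\beta H_t+uL_t}P(d\omega).$$
\end{itemize}
The critical strength is
$$u_c=\sup\{u\geq0:\ Q(\ln(\widehat Z_{t,u}/Z_t))=o(t)\}.$$
There is a \emph{depinning transition} if $0<u_c<\infty$.

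\section{Study of the directed polymers at an arbitrary temperature}

Throughout the paper, $\beta>0$ is fixed and is not assumed to be small. Unless otherwise stated, $c$ and $C$ are positive constants which depend only on $d,\beta,\nu$ and may change from line to line.

\subsection{The model with heavy tailed weights}

A tube of length $t$ and width $t^\xi$ contains about $t^{1+d\xi}$ points, and the largest of their weights is of order $t^{(1+d\xi)/\alpha}$. A Brownian path pays $t^{2\xi-1}$ to reach it. Equating both quantities with $t^\chi$ gives
\begin{equation}\label{eq:exp}
\chi=\frac{d+2}{2\alpha-d},\qquad\xi=\frac{1+\chi}{2}=\frac{\alpha+1}{2\alpha-d}.
\end{equation}
From now on, $\chi$ and $\xi$ denote these two numbers. The argument is due to Zhang \cite{Zh} and Krug \cite{Kr}, in the language of growing interfaces. Biroli, Bouchaud and Potters \cite{BBP} conjectured that (\ref{eq:exp}) is exact for polymers with $d=1$ and $2<\alpha<5$. See \cite{GLBR} for simulations.

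The closest rigorous results concern the lattice in dimension one. For $\alpha<2$, the largest weights account for the whole energy, and scaling limits were obtained in \cite{HM,AL,BT}. The borderline case $\alpha=2$ is studied in \cite{GGN}. For $\alpha>2$, Dey and Zygouras \cite{DZ} treat a regime in which $\beta$ tends to zero and the path remains diffusive.

At fixed $\beta$ and for $\alpha>d+1$, the situation is different. The small weights contribute an energy of order $t$, much larger than $t^\chi$, and they interact with the large weights at all intermediate scales. To our knowledge, (\ref{eq:exp}) had not been proved in this regime. Our main result is the following.

\begin{theorem}\label{th:main}
Let $d\geq1$ and $\beta>0$, and suppose that (\ref{eq:tail}) holds with
$$d+1<\alpha<2+\frac{3d}{2},\qquad\text{that is,}\qquad \frac12<\chi<1.$$
Then $Z_t<\infty$ $Q$-a.s., and there exist $f\in\R$ and $t_0>0$ such that, for all $t\geq t_0$,
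\begin{gather}
|Q(\ln Z_t)-ft|\leq Ct^\chi,\label{eq:mean}\\
c\,t^\chi\leq Q\big(|\ln Z_t-Q(\ln Z_t)|\big)\leq Ct^\chi,\label{eq:chi}\\
c\,t^\xi\leq Q\mu_t(|\omega_t|)\leq\big(Q\mu_t(|\omega_t|^2)\big)^{1/2}\leq Ct^\xi.\label{eq:xi}
\end{gather}
Moreover, for all $t\geq t_0$ and $K\geq1$,
\begin{equation}\label{eq:low}
Q\Big(\ln Z_t\geq ft+K^2t^\chi\ \text{ and }\ \mu_t(|\omega_t|\geq Kt^\xi)\geq\tfrac12\Big)\geq c\,K^{d-2\alpha}.
\end{equation}
\end{theorem}

\begin{rem}
The variables $t^{-\chi}(\ln Z_t-ft)$ are tight. By (\ref{eq:low}), the upper tail of any subsequential limit decays at most polynomially. Such a limit is therefore nondegenerate, and it is neither Gaussian nor of Tracy--Widom type. We do not prove that it is unique.
\end{rem}

\begin{rem}
The condition $\chi>1/2$ is used only to prove (\ref{eq:conc}) below, and (\ref{eq:conc}) also holds whenever $\Var(\ln Z_t)=O(t^{2\chi})$. The lower bound in (\ref{eq:chi}) then shows that $\Var(\ln Z_t)=o(t^{2\chi})$ is impossible for every $\alpha>d+1$.
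\end{rem}

\subsection{The model with a defect line}

Without disorder, $u_c>0$ exactly when $d\geq3$. In weak disorder the quenched and annealed free energies coincide, so $u_c>0$ follows from Jensen's inequality. This argument gives nothing at low temperature. The physics literature predicts a depinning transition in strong disorder for $d\geq2$, and none for $d=1$ \cite{TL,HN}. For $d=1$, the absence of a transition was proved for solvable last passage models by Basu, Sidoravicius and Sly \cite{BSS}. Bounds for lattice polymers were given by Alexander and Y{\i}ld{\i}r{\i}m \cite{AY}. We know of no earlier proof of a transition in strong disorder on $\R^d$ or $\Z^d$.

\begin{theorem}\label{th:pin}
Let $d\geq3$. There exists $u_0>0$, depending only on $d$, such that for all $\beta$ and $\nu$ as in Section 1.2, all $u\in[0,u_0]$ and all $t>0$,
$$0\leq Q\big(\ln(\widehat Z_{t,u}/Z_t)\big)\leq\ln2,\qquad Q\widehat\mu_{t,u}(e^{u_0L_t})\leq2.$$
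If $Q(\ln Z_t)=O(t)$, then $u_0\leq u_c<\infty$.
\end{theorem}

\begin{rem}
For $\nu=\delta_1$ we have $Q(\ln Z_t)\leq\ln Q(Z_t)=(e^\beta-1)t$. Thus the model of Comets and Yoshida has a depinning transition for every $\beta>0$ and $d\geq3$.
\end{rem}

\section{Proofs}

The two inequalities announced in the introduction are (\ref{eq:first}) and (\ref{eq:second}). Both come from shear invariance, a standard tool for continuous models (see for instance \cite{BCK,DEP}).

For a continuous $h:\R_+\to\R^d$, let $T_h\eta$ be the image of $\eta$ under $(s,x,a)\mapsto(s,x+h_s,a)$. It has the same law as $\eta$, and the energy of $\omega+h$ in $T_h\eta$ equals the energy of $\omega$ in $\eta$. Fix $t$. If $h$ is piecewise linear with $h_0=0$, put $\langle h,\omega\rangle=\int_0^t\dot h_s\cdot d\omega_s$. For a set $A$ of paths, define
$$Z_t^h(A)=P\big(e^{\beta H_t+\langle h,\omega\rangle-\langle h,h\rangle/2}1_A\big),\qquad
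\mu_t^h(A)=Z_t^h(A)/Z_t^h,$$
where $Z_t^h$ is the total mass. By the Cameron--Martin formula, $Z_t^h(A+h)$ computed in $T_h\eta$ equals $Z_t^0(A)$ computed in $\eta$. Hence
\begin{equation}\label{eq:shear}
\big(Z_t^h(A+h),\,Z_t^h\big)\overset{law}{=}\big(Z_t^0(A),\,Z_t\big).
\end{equation}

We will use this at several times simultaneously. Let $0=s_0<s_1<\dots<s_k\leq t$, and write $\tau_i=s_i-s_{i-1}$ and $\Delta_i\omega=\omega_{s_i}-\omega_{s_{i-1}}$. For $w\in(\R^d)^k$, let $h^w$ be the path which starts at $0$, is linear with increment $w_i$ on $[s_{i-1},s_i]$, and is constant after $s_k$. Set
$$A(w)=\{\omega_{s_i}\in U(w_1+\dots+w_i),\ 1\leq i\leq k\},\qquad m(w,v)=\mu_t^{h^v}(A(w)).$$
On $A(w)$ we have $|\Delta_i\omega-w_i|\leq2r$. The density of $\mu_t^{h^v}$ with respect to $\mu_t$ is proportional to $\exp(\sum_iv_i\cdot\Delta_i\omega/\tau_i)$. If $Z_t<\infty$ a.s., the integral of this exponential is a.s. finite for all $v$, by (\ref{eq:shear}) and convexity. Finally, (\ref{eq:shear}) gives
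\begin{equation}\label{eq:shear2}
\mu_t(A(w))\overset{law}{=}m(w+v,v).
\end{equation}

\subsection{Proof of Theorem \ref{th:main}}

We recall two facts about a Poisson process $\zeta$ with $\sigma$-finite intensity $\lambda$ (see \cite[Chapters 4 and 18]{LP}). The Mecke formula states that, for $\varphi\geq0$,
$$Q\Big(\sum_{z_1,\dots,z_k\in\zeta\text{ distinct}}\varphi(z_1,\dots,z_k,\zeta)\Big)
=\int Q\Big(\varphi\big(z_1,\dots,z_k,\zeta+\textstyle\sum_i\delta_{z_i}\big)\Big)\,d\lambda^{\otimes k}.$$
The Poincar\'e inequality, rewritten with this formula, states that for square integrable $G$,
\begin{equation}\label{eq:poinc}
\Var G\leq Q\Big(\sum_{z\in\zeta}\big(G(\zeta)-G(\zeta-\delta_z)\big)^2\Big).
\end{equation}

The following lemma is the main step. It says that, on average, the positions which the polymer can reach at cost $1/\theta$ fill no larger a volume than they do for Brownian motion, up to a constant. Its proof uses the change of variables introduced by Minty \cite{Mi} for monotone operators.

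\begin{lemma}\label{lem:first}
There exists $C$, depending only on $d$, with the following property. Let $\nu$ be any finite measure such that $Z_t<\infty$ a.s. Then for all $\theta\in\,]0,1]$, $k\geq1$ and $0<s_1<\dots<s_k\leq t$,
\begin{equation}\label{eq:first}
\int_{(\R^d)^k}Q\Big(\mu_t\big(\omega_{s_i}\in U(x_i),\ 1\leq i\leq k\big)^\theta\Big)dx
\leq C^k\prod_{i=1}^k\Big(\frac{1+\tau_i}{\theta}\Big)^{d/2}.
\end{equation}
\end{lemma}

\proof
Let $\kappa_i=\tau_i/(2+2\tau_i)\leq1/2$. To $w$ we associate $v=(-\kappa_iw_i)_{i\leq k}$ and $y=w+v$, and we put $M(w)=m(y,v)$. The change of variables $x_i=w_1+\dots+w_i$ and (\ref{eq:shear2}) show that the left side of (\ref{eq:first}) equals $Q(\int M(w)^\theta dw)$. We bound this integral for a fixed environment.

Take another point $w'$, with associated $v'$ and $y'$, and let $z=w-w'$. The density of $\mu_t^{h^v}\otimes\mu_t^{h^{v'}}$ with respect to $\mu_t^{h^{v'}}\otimes\mu_t^{h^v}$ is
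$$\exp\Big(-\sum_{i=1}^k\frac{\kappa_i}{\tau_i}\,z_i\cdot(\Delta_i\omega-\Delta_i\omega')\Big),$$
because the normalizing constants cancel. On $A(y)\times A(y')$, the vector $\Delta_i\omega-\Delta_i\omega'$ is within distance $4r$ of $(1-\kappa_i)z_i$. On this set,
$$-z_i\cdot(\Delta_i\omega-\Delta_i\omega')\leq-\tfrac12|z_i|^2+4r|z_i|\leq-\tfrac14|z_i|^2+16r^2.$$
We integrate the density over $A(y)\times A(y')$. Since the reference measure is a probability, we obtain
$$M(w)M(w')\leq\exp\Big(8r^2k-\sum_{i=1}^k\frac{|w_i-w_i'|^2}{8(1+\tau_i)}\Big).$$
Now choose $w'$ such that $M(w')\geq\frac12\sup M$. Then $M(w)^2\leq2M(w)M(w')$ for every $w$, and a Gaussian integration gives
$$\int M(w)^\theta dw\leq\sqrt2\,e^{4r^2k}\prod_{i=1}^k\Big(\frac{16\pi(1+\tau_i)}{\theta}\Big)^{d/2}.$$
\qed

For the rest of this subsection we work under the assumptions of Theorem \ref{th:main}. Put $q=\alpha-d/2$, so that
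$$q\chi=1+d/2,\qquad q>3/2.$$
We divide the environment into independent layers. Layer $0$ contains the points with weight in $]0,1]$, and layer $j\geq1$ contains those with weight in $]2^{j-1},2^j]$. The space-time intensity $\nu_j$ of layer $j$ is at most $C2^{-j\alpha}$. Let $N_j(\omega)$ be the number of points of layer $j$ collected up to time $t$. For a finite set $J$ of layers, let $Z_J$ and $\mu_J$ be the partition function and the polymer measure at time $t$ built from these layers only. Their weights are bounded, so $Q(Z_J)<\infty$.

Since the constant in Lemma \ref{lem:first} does not depend on $\nu$, we can estimate the effect of one layer uniformly in the others. We do so by the fractional moment method (see \cite{CV} for its use with polymers).

\begin{lemma}\label{lem:layer}
Let $\ell_j=2^{j/\chi}$. For $t\geq1$, $J$ finite and $j\notin J$,
$$Q\Big(\ln\mu_J\big(e^{2^{j+1}\beta N_j}\big)\Big)\leq C\,2^j\min\Big\{\frac t{\ell_j},\Big(\frac t{\ell_j}\Big)^{1+d/2}\Big\}.$$
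\end{lemma}

\proof
Let $X=\mu_J(e^{2^{j+1}\beta N_j})$ and $\theta=2^{-j}$. Summing over the finite sets $S$ of points of layer $j$ with time at most $t$, we have
$$X^\theta\leq\sum_Se^{2\beta|S|}\,\mu_J(\omega\text{ collects every point of }S)^\theta.$$
Layer $j$ is independent of $\mu_J$, and $\nu_j\theta^{-d/2}\leq C2^{-jq}=C\ell_j^{-1-d/2}$. The Mecke formula and Lemma \ref{lem:first} therefore give, for every $\gamma>0$,
\begin{align*}
Q(X^\theta)&\leq1+\sum_{k\geq1}\big(C\ell_j^{-1-d/2}\big)^k\int_{\tau_1+\dots+\tau_k\leq t}\prod_{i=1}^k(1+\tau_i)^{d/2}\,d\tau\\
&\leq1+e^{\gamma t}\sum_{k\geq1}\Big(C\ell_j^{-1-d/2}\big(\gamma^{-1}+\gamma^{-1-d/2}\big)\Big)^k.
\end{align*}
In the second line we bounded the indicator of the domain by $e^{\gamma(t-\sum\tau_i)}$.

Let $T=\min(t,\ell_j)\geq1$ and $\gamma=B/T$. If the constant $B\geq1$ is large enough, the ratio of the geometric series is at most $\frac12(T/\ell_j)^{1+d/2}$. Then
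$$Q(X^\theta)\leq1+e^{Bt/T}(T/\ell_j)^{1+d/2}.$$
The logarithm of the right side is at most $e^B(t/\ell_j)^{1+d/2}$ if $t\leq\ell_j$, and at most $(B+1)t/\ell_j$ otherwise. We conclude with $Q(\ln X)\leq\theta^{-1}\ln Q(X^\theta)$.
\qed

\begin{corollary}\label{cor:conc}
Let $\Phi(t)=Q(\ln Z_t)$. For $t\geq1$ and $K\geq1$, we have $0\leq\Phi(t)\leq Ct$ and
\begin{equation}\label{eq:conc}
Q\Big(\big(|\ln Z_t-\Phi(t)|-Kt^\chi\big)_+\Big)\leq CK^{-1/4}t^\chi.
\end{equation}
\end{corollary}

\proof
Let $F_n=\ln Z_{\{0,\dots,n\}}$ and $F_{-1}=0$. Then $F_n$ increases to $F=\ln Z_t$, and
$$0\leq F_j-F_{j-1}\leq\ln\mu_{\{0,\dots,j-1\}}(e^{2^j\beta N_j}).$$
Since $\chi<1$, Lemma \ref{lem:layer} gives $Q(F)\leq Ct\sum_j2^{j(1-1/\chi)}\leq Ct$. Since $q>1$, it also gives
\begin{equation}\label{eq:large}
Q(F-F_n)\leq Ct^{1+d/2}\sum_{j>n}2^{j(1-q)}\leq Ct^\chi\,(t^\chi/2^n)^{q-1}.
\end{equation}

Next we bound the variance of $F_n$, which is finite because $F_n\geq0$ and $Q(e^{F_n})<\infty$. Write $\mu=\mu_{\{0,\dots,n\}}$, and for $j\leq n$ let $J=\{0,\dots,n\}\setminus\{j\}$. The energy collected from layer $j$ lies between $0$ and $2^jN_j$. Hence
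$$2^j\beta\,\mu(N_j)\leq\ln\mu(e^{2^j\beta N_j})\leq\ln\mu_J(e^{2^{j+1}\beta N_j}),$$
and so $Q\mu(N_j)\leq Ct/\ell_j$. By Jensen's inequality, removing a point $(s,x,a)$ with $s\leq t$ decreases $F_n$ by an amount between $0$ and $\beta a\,\mu(\omega_s\in U(x))$. The square of this amount is at most $\beta^2a^2\mu(\omega_s\in U(x))$. Thus (\ref{eq:poinc}) and $\chi>1/2$ give
\begin{equation}\label{eq:small}
\Var F_n\leq\beta^2\sum_{j\leq n}4^j\,Q\mu(N_j)\leq Ct\,2^{n(2-1/\chi)}=Ct^{2\chi}(2^n/t^\chi)^{2-1/\chi}.
\end{equation}

Choose $n$ with $\sqrt K\,t^\chi\leq2^n<2\sqrt K\,t^\chi$. By (\ref{eq:large}) and (\ref{eq:small}), the left side of (\ref{eq:conc}) is at most
$$\frac{\Var F_n}{Kt^\chi}+2Q(F-F_n)\leq Ct^\chi\big(K^{-1/(2\chi)}+K^{-(q-1)/2}\big)\leq CK^{-1/4}t^\chi.$$
\qed

We now pass from the free energy to the path.

\begin{lemma}\label{lem:disp}
For $t\geq1$ and $0\leq s\leq t$, we have $Q\mu_t(|\omega_s|^2)\leq Ct^{1+\chi}$.
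\end{lemma}

\proof
For $v\in\R^d$, let $G(v)=\ln P(e^{\beta H_t+v\cdot\omega_s})-s|v|^2/2$. By (\ref{eq:shear}), $G(v)$ has the law of $\ln Z_t$. Put $\rho_j=2^jt^{(\chi-1)/2}$ and
$$Y=\sum_{j\geq0}\sum_{\mathbf e}\big(G(\rho_j\mathbf e)-G(0)-2\cdot4^jt^\chi\big)_+,$$
where $\mathbf e$ runs over the coordinate vectors and their opposites. By (\ref{eq:conc}) with $K=4^j$, we have $Q(Y)\leq Ct^\chi$.

Let $j\geq0$ be the smallest integer such that $b:=4^jt^\chi\geq Y$. Then $1\leq b\leq t^\chi+4Y$ and $t\rho_j^2=b$. For each $\mathbf e$,
$$\ln\mu_t(e^{\rho_j\mathbf e\cdot\omega_s})=G(\rho_j\mathbf e)-G(0)+s\rho_j^2/2\leq2b+Y+b/2\leq4b.$$
So $\mu_t(\rho_j\mathbf e\cdot\omega_s\geq4b+x)\leq e^{-x}$ for $x\geq0$. It follows that $\mu_t(|\omega_s|^2)\leq Cb^2/\rho_j^2=Ctb$, and we take the expectation.
\qed

For the lower bounds we need the cost of forcing the polymer through a prescribed point. Define the point to point partition function
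$$Z(s,x;t,y)=p(t-s,x,y)\,P_{s,t}^{x,y}(e^{\beta H_{s,t}}),$$
where $P_{s,t}^{x,y}$ is the law of the Brownian bridge from $(s,x)$ to $(t,y)$. Let $g(t)=Q(\ln Z(0,0;t,0))$, so that $g(t)\geq-\frac d2\ln(2\pi t)$. Invariance under $T_h$ with $h$ affine gives
\begin{equation}\label{eq:par}
Q\big(\ln Z(s,x;t,y)\big)=g(t-s)-\frac{|y-x|^2}{2(t-s)}.
\end{equation}
Deducing a rate of convergence from concentration is a classical step, see \cite{HoN,AZ}. It usually costs a logarithmic factor, which (\ref{eq:par}) allows us to avoid.

\begin{lemma}\label{lem:mean}
There exists $f\in\R$ such that, for $t\geq1$,
$$|g(t)-ft|+|\Phi(t)-ft|\leq Ct^\chi.$$
\end{lemma}

\proof
We have
$$Z_t=\int Z(0,0;t,y)\,dy,\qquad Z(0,0;s+t,0)=\int Z(0,0;s,y)Z(s,y;s+t,0)\,dy.$$
Restrict both integrals to $U(0)$ and apply Jensen's inequality and (\ref{eq:par}). For $s,t\geq1$, this gives
\begin{equation}\label{eq:super}
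\Phi(t)\geq g(t)-r^2,\qquad g(s+t)\geq g(s)+g(t)-r^2.
\end{equation}
With Corollary \ref{cor:conc}, we see that $g$ is locally bounded on $[1,\infty[$ and that $g(t)\leq Ct$. By superadditivity, $f=\lim g(t)/t$ exists and is finite, and $D(t):=ft-g(t)\geq-r^2$. To bound $D$ from above, we prove two inequalities for $1\leq\ell<T$.

First, $Z(0,0;T+\ell,0)=Z_T\,\mu_T(Z(T,\omega_T;T+\ell,0))$, and the environment after time $T$ is independent of $\mu_T$. Jensen's inequality, (\ref{eq:par}) and Lemma \ref{lem:disp} give
\begin{equation}\label{eq:B}
g(T+\ell)\geq\Phi(T)+g(\ell)-CT^{1+\chi}/\ell.
\end{equation}

Second, let $\varrho(x)=Z(0,0;T,x)/Z_T$ and $Y(x)=\int Z(T,x;2T-\ell,y)\,dy$. The field $Y$ is stationary and independent of the probability density $\varrho$. Let $X$ be a copy of the field $Z(0,0;\ell,\cdot)$ which is independent of $\eta$. Then $\int XY$ has the law of $Z_T$. For $z\in U(0)$, put
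$$I_z=\int\varrho(x-z)Y(x)\,dx,\qquad\pi_z(dx)=I_z^{-1}\varrho(x-z)Y(x)\,dx.$$
Since $\int_{U(0)}\varrho(x-z)\,dz\leq1$, two applications of Jensen's inequality give
$$\ln\int XY\geq\ln\int_{U(0)}I_z\,\pi_z(X)\,dz\geq\int_{U(0)}\big(\ln I_z+\pi_z(\ln X)\big)\,dz.$$
By stationarity of $Y$, we have $Q(\ln I_z)=\Phi(2T-\ell)-\Phi(T)$ and
$$Q\pi_z(|x|^2)=Q\mu_{2T-\ell}(|\omega_T+z|^2)\leq CT^{1+\chi}.$$
Taking expectations and using (\ref{eq:par}) for $X$, we obtain
\begin{equation}\label{eq:A}
2\Phi(T)\geq\Phi(2T-\ell)+g(\ell)-CT^{1+\chi}/\ell.
\end{equation}

Together, (\ref{eq:super}), (\ref{eq:B}) and (\ref{eq:A}) give
$$2g(T+\ell)\geq g(2T-\ell)+3g(\ell)-CT^{1+\chi}/\ell.$$
Since $0<\chi<1$, we can fix $\varepsilon\in\,]0,1/3[$ such that $\sigma:=\frac12((2-3\varepsilon)^\chi+3\varepsilon^\chi)<1$. Taking $\ell=\varepsilon t$ and $T=t-\ell$, we get for $t\geq1/\varepsilon$
$$2D(t)\leq D((2-3\varepsilon)t)+3D(\varepsilon t)+Ct^\chi.$$
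This inequality is unchanged if $D(t)$ is replaced by $D(t)-\delta t$. For $\delta>0$, the quantity
$$M_\delta=\sup_{t\geq1}t^{-\chi}(D(t)-\delta t)_+$$
is finite, because $D(t)=o(t)$. It satisfies
$$M_\delta\leq\max\Big\{\sup_{[1,1/\varepsilon]}|D|,\ \sigma M_\delta+C\Big\}.$$
So $M_\delta$ is bounded uniformly in $\delta$, and letting $\delta\downarrow0$ gives $D(t)\leq Ct^\chi$. The estimate on $\Phi$ now follows from (\ref{eq:super}) and from (\ref{eq:B}) with $\ell=T/2$, the range $1\leq T\leq2$ being trivial.
\qed

\medskip
\noindent\emph{Proof of Theorem \ref{th:main}.}
Finiteness of $Z_t$ and the upper bound in (\ref{eq:chi}) are in Corollary \ref{cor:conc}. The upper bound in (\ref{eq:xi}) is Lemma \ref{lem:disp}, and (\ref{eq:mean}) is Lemma \ref{lem:mean}. The lower bounds in (\ref{eq:chi}) and (\ref{eq:xi}) follow from (\ref{eq:mean}) and from (\ref{eq:low}) with $K$ a large constant. It remains to prove (\ref{eq:low}). Let $E$ be the event appearing there. We show that adding one well placed heavy point produces $E$ with probability at least $1/2$.

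Let $t\geq2$ satisfy $t^\xi\geq r$. Take $s\in[t/2,t[$ and $x$ with $3Kt^\xi\leq|x|\leq4Kt^\xi$. Put $A=\{\omega_s\in U(x)\}$ and
$$X(v)=\ln P\big(e^{\beta H_t+v\cdot(\omega_t-\omega_s)}1_A\big)-(t-s)|v|^2/2.$$
The shear $h_u=(u-s)_+v$ leaves $A$ invariant, so by (\ref{eq:shear}) the law of $X(v)$ does not depend on $v$. Jensen's inequality on $U(x)$, (\ref{eq:par}) and Lemma \ref{lem:mean} give
$$Q(X(0))\geq g(s)-\frac{(|x|+r)^2}{2s}+\Phi(t-s)\geq ft-CK^2t^\chi.$$
When $t-s<1$, we simply used $\Phi\geq0$. Since $X(0)\leq\ln Z_t$, there is a constant $C_1\geq1$ such that
$$Q(|X(0)-ft|)\leq Q(\ln Z_t-X(0))+Q(|\ln Z_t-ft|)\leq C_1K^2t^\chi.$$

Define
$$b=8C_1K^2t^\chi,\qquad\varepsilon=\frac1{200\,C_1},\qquad\rho=\sqrt{\frac b{\varepsilon t}},\qquad\mathbf e=\frac x{|x|},$$
and suppose from now on that $s\geq(1-\varepsilon)t$. Then $b\geq8$, $(t-s)\rho^2\leq b$ and $\rho Kt^\xi=5b$. By Markov's inequality, with probability at least $5/8$ the three variables $\ln Z_t$, $X(0)$ and $X(-\rho\mathbf e)$ are all within distance $b$ of $ft$.

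Assume that this happens, and add to $\eta$ a point $(s,x,a)$ with $\beta a\geq4b$. Denote by $Z_t'$ and $\mu_t'$ the new partition function and polymer measure. Then
$$\ln Z_t'\geq\beta a+X(0)\geq ft+3b,\qquad\mu_t'(A^c)\leq Z_t/Z_t'\leq e^{-2b}.$$
The new point does not change the conditional law given $A$, so
\begin{align*}
\mu_t'\big(\mathbf e\cdot(\omega_t-\omega_s)\leq-Kt^\xi\,\big|\,A\big)
&\leq\exp\Big(X(-\rho\mathbf e)-X(0)+\frac{(t-s)\rho^2}2-\rho Kt^\xi\Big)\\
&\leq e^{-2b}.
\end{align*}
Thus, with $\mu_t'$-probability at least $1-2e^{-2b}\geq1/2$,
$$|\omega_t|\geq\mathbf e\cdot\omega_t\geq|x|-r-Kt^\xi\geq Kt^\xi.$$

We have proved that $Q(\eta+\delta_z\in E)\geq1/2$ for every $z$ in
$$\Lambda=[(1-\varepsilon)t,t[\ \times\{3Kt^\xi\leq|x|\leq4Kt^\xi\}\times[4b/\beta,\infty[.$$
The variable $N=\eta(\Lambda)$ is Poisson. By (\ref{eq:tail}) and the identity $1+d\xi=\alpha\chi$, its mean satisfies
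$$\lambda\geq c\,t\,(Kt^\xi)^d(K^2t^\chi)^{-\alpha}=cK^{d-2\alpha}.$$
The Mecke formula and the Cauchy--Schwarz inequality give
$$\lambda/2\leq Q(N1_E)\leq\sqrt{(\lambda+\lambda^2)\,Q(E)}.$$
Therefore $Q(E)\geq\lambda/(4+4\lambda)\geq cK^{d-2\alpha}$.
\qed

\subsection{Proof of Theorem \ref{th:pin}}

Here we only assume that $Z_t<\infty$ a.s. The second inequality states that the Gaussian upper bound on return probabilities holds for the averaged polymer, uniformly in the temperature.

\begin{lemma}\label{lem:second}
There exists $C$, depending only on $d$, such that for all $k\geq1$ and $0<s_1<\dots<s_k\leq t$,
\begin{equation}\label{eq:second}
Q\mu_t\big(\omega_{s_i}\in U(0),\ 1\leq i\leq k\big)\leq C^k\prod_{i=1}^k(1+\tau_i)^{-d/2}.
\end{equation}
\end{lemma}

\proof
Let $W_i=5r\Z^d\cap[0,\sqrt{\tau_i}]^d$ and $W=W_1\times\dots\times W_k$. Then $|W_i|\geq c(1+\tau_i)^{d/2}$, with $c$ depending only on $d$. The events $A(w)$, $w\in W$, are disjoint, because $|\Delta_i\omega-w_i|\leq2r$ on $A(w)$. Let $A$ be their union.

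For $w\in W$ and $\omega\in A$, we have $|w_i\cdot\Delta_i\omega|/\tau_i\leq2d$. This is clear if $W_i=\{0\}$. Otherwise $\sqrt{\tau_i}\geq5r$, so that $|w_i|\leq\sqrt{d\tau_i}$ and $|\Delta_i\omega|\leq2\sqrt{d\tau_i}$. The density of $\mu_t^{h^w}$ with respect to $\mu_t$ therefore varies on $A$ by a factor at most $e^{4dk}$, and
$$m(w,w)\leq\mu_t^{h^w}(A(w)\mid A)\leq e^{4dk}\,\mu_t(A(w)\mid A).$$
Summing over $w$ gives $\sum_{w\in W}m(w,w)\leq e^{4dk}$. By (\ref{eq:shear2}), each term of this sum has the law of $\mu_t(A(0))$. Hence $Q\mu_t(A(0))\leq e^{4dk}/|W|$.
\qed

\medskip
\noindent\emph{Proof of Theorem \ref{th:pin}.}
Expanding the exponential and applying Lemma \ref{lem:second}, we get
\begin{align*}
Q\mu_t(e^{2u_0L_t})&=1+\sum_{k\geq1}(2u_0)^k\int_{0<s_1<\dots<s_k\leq t}Q\mu_t(A(0))\,ds\\
&\leq\sum_{k\geq0}\Big(2u_0C\int_0^\infty(1+\tau)^{-d/2}d\tau\Big)^k.
\end{align*}
The integral is finite since $d\geq3$, so the sum is at most $2$ for some $u_0=u_0(d)>0$.

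Let $0\leq u\leq u_0$. Then $\widehat Z_{t,u}/Z_t=\mu_t(e^{uL_t})$ is at least $1$ and has mean at most $2$. The first estimate follows from Jensen's inequality. The second follows from
$$\widehat\mu_{t,u}(e^{u_0L_t})=\frac{\mu_t(e^{(u+u_0)L_t})}{\mu_t(e^{uL_t})}\leq\mu_t(e^{2u_0L_t}).$$
In particular $u_c\geq u_0$. Finally, for $t\geq1$ and every $u\geq0$,
$$\widehat Z_{t,u}\geq e^{ut}P\big(\omega_s\in U(0)\text{ for all }s\leq t\big)\geq e^{(u-C)t}.$$
If $Q(\ln Z_t)=O(t)$, this shows that $u_c<\infty$.
\qed

\end{document}
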